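# Anisotropic multi-phase Brakke flows via thresholding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that anisotropic multi-phase mean curvature flow has a global Brakke solution in every dimension, starting from any partition of finite perimeter. The anisotropy may be any smooth, even and uniformly convex one. No hypothesis such as non-fattening or convergence of energies is needed. The solution is rectifiable, it is integral if the surface tensions are integers, and the phases move with its anisotropic mean curvature. We construct it by a thresholding scheme whose second step is penalized by the anisotropic interfacial energy. The scheme retains the minimizing movements structure that Laux and Otto used in the isotropic case. The missing monotonicity formula is replaced by a decay estimate for the volume of tubes around the interfaces.

## 1 Introduction

### 1.1 Context

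The energy density of a grain boundary depends on the two adjacent grains and on the normal $\nu$ of the boundary. We consider densities $\sigma_{ij}\varphi(\nu)$ and the corresponding gradient flow, in which each interface moves with its anisotropic mean curvature. Topological changes are unavoidable, so global solutions have to be weak ones.

For the area functional, Brakke's notion of solution [8] has a well-developed existence theory. Ilmanen obtained solutions from the Allen–Cahn equation [19] and by elliptic regularization [20]. Kim and Tonegawa [21] constructed multi-phase solutions, and Stuvard and Tonegawa [29] showed that the grains can be made to move with the mean curvature. Recently, Laux and Takasao [24] obtained multi-phase Brakke flows from an Allen–Cahn system, and De Gennaro and Stuvard [11] showed that flat flows are Brakke flows. In this theory, monotonicity formulas keep the limiting measures concentrated on hypersurfaces. Such formulas are essentially special to the area [1].

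For anisotropic energies and two phases there are viscosity solutions [10] and flat flows [3], but results on the level of energy measures are conditional. Laux, Stinson and Ullrich [23] assume the convergence of the energies. The closest work to ours is that of Antonini, De Rosa, Morini and Stuvard [5]. They carry out elliptic regularization in all dimensions and for general norms, under a non-fattening assumption. Another substitute for monotonicity would be an anisotropic Michael–Simon inequality, see De Philippis and Pigati [13] for nearly isotropic surfaces in $\mathbb R^3$. We use no inequality of this kind. To our knowledge, the unconditional existence of anisotropic Brakke flows in arbitrary dimension has been open, even for two phases. — We prove it here for any number of phases.

Our scheme draws on the work of Laux and Otto [22] on the thresholding scheme of Merriman, Bence and Osher [27]. They use the observation of Esedoğlu and Otto [16] that thresholding is a minimizing movements scheme whose metric is a Gaussian convolution. They pass to the limit in its inner variations, and they identify the velocity by freezing the normal on small balls where the limit is flat. Their result is isotropic and, like that of Luckhaus and Sturzenhecker [26], assumes that the energies converge.

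We keep their metric, but we add the anisotropic energy to the thresholding step and shrink the kernel from width $\sqrt h$ to width $Mh$. The resulting scheme is also related to Chambolle's algorithm [9], and to a scheme of Laux and Poiatti with a regularized distance (see the account in [5]).

### 1.2 Informal summary of the proof

In Section 2 we derive the energy estimate from the minimizing movements structure. A convolved characteristic function takes values in $[0,1]$, so the force in each step is bounded by a multiple of $M$. For fixed $M$ the iterates are therefore almost minimizers, and the convergence of energies assumed in [22] holds automatically.

In Section 3 we show that a single step satisfies Brakke's inequality up to a small error, provided $M$ is large and $h$ is small depending on $M$.

Sending $M\to\infty$ destroys the density bounds of almost minimizers. Section 4, which contains the main new estimate, restores a density bound that is uniform in $M$. The distance to the interfaces is an approximate supersolution of an equation in divergence form. As a consequence, after a time $R^2$ the volume of a tube of width comparable to $R$ is controlled by $R$ times the energy. This is a parabolic relative of the Heintze–Karcher inequality [18].

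In Section 5 we pass to the limit. An argument of Ilmanen [19] converts the tube estimate into positive upper density, and rectifiability then follows from [6].

### 1.3 Notation

We work on the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ with $d\ge2$ and $P\ge 2$ phases. The anisotropy $\varphi$ is even and one-homogeneous, it is positive and smooth away from the origin, and $D^2\varphi(\nu)$ is positive definite on $\nu^\perp$. In particular, for $p,p'\neq0$,
$$|D\varphi(p)\cdot p'|\le\varphi(p'),\quad\text{with equality only if } p \text{ and } p' \text{ are parallel.}\tag{1.1}$$
The matrix $\sigma$ is symmetric, with $\sigma_{ii}=0$ and $\sigma_{ij}>0$ for $i\neq j$. As in [22] we require
$$\sigma_{ij}<\sigma_{ik}+\sigma_{kj}\ \text{ for distinct } i,j,k,\qquad z\cdot\sigma z\le0\ \text{ if } \textstyle\sum_iz_i=0.$$

A map $\chi\in BV(\mathbb T^d;\{e_1,\dots,e_P\})$ is called *admissible*. We write $\Omega_i=\{\chi_i=1\}$ and $\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$. On $\Sigma_{ij}$, $i<j$, we let $\nu$ be the outer normal of $\Omega_i$. We set
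$$\omega_\chi:=\sum_{i<j}\sigma_{ij}\,\mathcal H^{d-1}\llcorner\Sigma_{ij},\qquad E(\chi,\zeta):=\int\zeta\,\varphi(\nu)\,d\omega_\chi,\qquad E(\chi):=E(\chi,1).$$
For continuous $\zeta\geq0$, the functional $E(\cdot,\zeta)$ is lower semi-continuous in $L^1$ [4].

Given a time step $h$ and a parameter $M\ge1$, put
$$\ell:=Mh,\qquad\lambda:=\sqrt{\pi/2}\,M,$$
and let $G$ be the centered Gaussian kernel with covariance $\ell^2\,\mathrm{Id}$.

**Algorithm 1.** Given an admissible $\chi^{n-1}$, obtain $\chi^n$ in two steps.

1. Convolution step: $f^n:=\lambda\,\sigma\,G*\chi^{n-1}$.
2. Penalized thresholding step: let $\chi^n$ be any admissible minimizer of $E(\chi)+\int f^n\cdot\chi\,dx$.

Without the term $E$, the second step would select the smallest component of $f^n$ at each point, which is ordinary thresholding. With
$$N(\chi):=\frac\lambda2\int\chi\cdot\sigma\,G*\chi\,dx,$$
expanding the square as in [16] shows that
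$$\chi^n\in\operatorname{argmin}_\chi\big\{E(\chi)+N(\chi)-N(\chi-\chi^{n-1})\big\}.\tag{1.2}$$
The metric term $-N(\chi-\chi^{n-1})$ is non-negative by the second assumption on $\sigma$.

We write $\omega^n:=\omega_{\chi^n}$, $K^n:=\operatorname{spt}\omega^n$, $E_0:=E(\chi^0)$, and $\chi^h(t):=\chi^n$ for $t\in[nh,(n+1)h)$. With $\Phi$ the standard normal distribution function, let
$$\beta(V):=\lambda\big(2\Phi(V/M)-1\big)=\int_0^Ve^{-s^2/2M^2}\,ds.$$
The constants $c,C$ and those implicit in $\lesssim$ and $\ll$ depend only on $d,P,\sigma,\varphi$. We always assume $M^3h\ll1$.

### 1.4 Main result

**Definition 1.1 (Anisotropic Brakke flow).** A family $(\mu_t,\chi(t))_{t\ge0}$ of Radon measures and admissible partitions is an *anisotropic Brakke flow with initial data $\chi^0$* if the following hold.

(a) For a.e. $t$ we have $\mu_t=\varphi(\nu)\,\omega_t$, where $\omega_t$ is a $(d-1)$-rectifiable measure with normal $\nu$. There is a vector field $\mathbf H\in L^2(\omega_t\,dt)$, parallel to $\nu$, such that for a.e. $t$ and all $\xi\in C^1(\mathbb T^d;\mathbb R^d)$
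$$\int\big(\varphi(\nu)\,\nabla\cdot\xi-\nu\cdot\nabla\xi\,D\varphi(\nu)\big)\,d\omega_t=-\int\mathbf H\cdot\xi\,d\omega_t.\tag{1.3}$$

(b) For all $0\le t_1<t_2$ and all non-negative $\zeta\in C^1([0,\infty)\times\mathbb T^d)$,
$$\mu_t(\zeta(t))\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(-\zeta|\mathbf H|^2+(\mathbf H\cdot\nu)\,D\varphi(\nu)\cdot\nabla\zeta+\varphi(\nu)\,\partial_t\zeta\Big)\,d\omega_t\,dt.\tag{1.4}$$

(c) We have $\chi\in C^{1/2}([0,\infty);L^1)$, $\chi(0)=\chi^0$, and $\mu_t\ge E(\chi(t),\cdot)$ for all $t$. Moreover $\mu_t\rightharpoonup\mu_0=E(\chi^0,\cdot)$ as $t\downarrow0$.

(d) With $\nu_i$ the outer normal of $\Omega_i(t)$, we have $\partial_t\chi_i=(\mathbf H\cdot\nu_i)\,|\nabla\chi_i|\,dt$ as distributions.

For a smooth evolution, (1.3) encodes the anisotropic mean curvature and Herring's condition at the junctions. Conditions (c) and (d) prevent the solution from vanishing at will.

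**Theorem 1.2.** *Let $\chi^0$ be admissible. There is a choice $M=M(h)\to\infty$ such that every sequence $h\downarrow0$ has a subsequence along which, for all $t\ge0$,*
$$\chi^h(t)\to\chi(t)\ \text{ in } L^1,\qquad E(\chi^h(t),\cdot)\rightharpoonup\mu_t,$$
*where $(\mu_t,\chi(t))$ is an anisotropic Brakke flow with initial data $\chi^0$. If all $\sigma_{ij}$ are integers, then $\omega_t$ has integer density for a.e. $t$.*

**Remark 1.3.** The mobility of $\Sigma_{ij}$ is $1/\sigma_{ij}$, as in [22], and does not depend on the normal. Non-smooth norms, which [5] allows, are not covered. The choice of $M(h)$ comes from a compactness argument and is not explicit.

## 2 Basic estimates

### 2.1 Results

**Lemma 2.1 (Energy and first variation).** *We have $E(\chi^n)\le2E_0$ for all $n$. For $n\ge1$ the measure $\omega^n$ satisfies (1.3) with*
$$\mathbf H^n=-H^n\nu,\qquad H^n:=\frac{f^n_j-f^n_i}{\sigma_{ij}}\ \text{ on }\Sigma_{ij},\qquad|H^n|\lesssim M.$$

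The next lemma localizes the minimality of $\chi^n$, at the price of a crude transport term.

**Lemma 2.2 (Localized minimality).** *For $n\geq1$, smooth $\zeta\ge0$ and admissible $\tilde\chi$,*
$$E(\chi^n,\zeta)\le E(\tilde\chi,\zeta)+\int\zeta f^n\cdot(\tilde\chi-\chi^n)\,dx+C\int|\nabla\zeta|\,|\tilde\chi-\chi^n|\,dx.\tag{2.1}$$
*If $\psi\ge0$ and $|\nabla\zeta|+\psi\ll M\zeta$, then pointwise*
$$\zeta f^n\cdot(\chi^{n-1}-\chi^n)+\big(C|\nabla\zeta|+\psi+cM\zeta\big)|\chi^n-\chi^{n-1}|\lesssim M\zeta\,|G*\chi^{n-1}-\chi^{n-1}|,\tag{2.2}$$
*and consequently*
$$E(\chi^n,\zeta)-E(\chi^{n-1},\zeta)+\int(\psi+cM\zeta)\,|\chi^n-\chi^{n-1}|\,dx\lesssim\|\zeta\|_\infty M^2hE_0.\tag{2.3}$$

The following is a version of Leonardi's infiltration lemma [25].

**Lemma 2.3 (Elimination).** *Let $n\ge1$ and $r\ll1/M$, and let $I$ be a set of one or two phases. If the remaining phases of $\chi^n$ occupy a volume $\ll r^d$ in $B_r(x)$, then they are absent from $B_{r/2}(x)$. Furthermore,*
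$$\omega^n(B_r(x))\gtrsim r^{d-1}\quad\text{for } x\in K^n.\tag{2.4}$$

We also use the regularity theory of almost minimizers [7, 15], in the following form. Call $\Omega$ a $\Lambda$-minimizer in a ball $B$ if no modification $\Omega'$ inside $B$ lowers $\int_{\partial^*\Omega}\varphi(\nu)\,d\mathcal H^{d-1}$ by more than $\Lambda|\Omega\triangle\Omega'|$. Suppose that $\Lambda$-minimizers converge in $L^1(B)$ to $\Omega$, and let $x\in\partial^*\Omega\cap B$. Then in a fixed neighborhood of $x$ they are eventually subgraphs over $\nu(x)^\perp$ of functions that converge in $C^1$.

**Lemma 2.4 (No loss of energy for fixed $M$).** *Fix $M$ and let $h\to0$. Suppose that iterates $\chi^{n}$, $n=n(h)\ge1$, converge in $L^1$ to $\chi^*$. Then $E(\chi^n,\cdot)\rightharpoonup E(\chi^*,\cdot)$. Moreover, every $x\in\Sigma_{ij}(\chi^*)$ has a neighborhood in which, for small $h$, only the phases $i$ and $j$ of $\chi^n$ are present. In this neighborhood $\Omega^n_i$ is a subgraph over $\nu(x)^\perp$, and the graphs converge in $C^1$.*

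### 2.2 Proofs

We will use the elementary bound
$$\int\kappa\,|G*\chi-\chi|\,dx\lesssim\ell\int(\kappa+o(1))\,d\omega_\chi\tag{2.5}$$
for continuous $\kappa\ge0$. The term $o(1)$ vanishes as $\ell\to0$, depends only on $\kappa$, and is absent for $\kappa=1$. This follows by averaging the inequality $\int\kappa|\chi(\cdot+z)-\chi|\,dx\le|z|\int\sup_{B_{|z|}(x)}\kappa\;d|\nabla\chi|(x)$ against $G$.

*Proof of Lemma 2.1.* Comparing $\chi^n$ with $\chi^{n-1}$ in (1.2) shows that $E+N$ does not increase. On admissible functions $N\ge0$. Since $\chi^0\cdot\sigma\chi^0=0$, (2.5) gives $N(\chi^0)\lesssim\lambda\ell E_0\lesssim M^2hE_0$. This proves the energy bound.

Now deform $\chi^n$ by the flow of $\xi$. The derivative of $E$ is the left-hand side of (1.3), and the derivative of $\int f^n\cdot\chi\,dx$ is $\sum_{i<j}\int_{\Sigma_{ij}}(f_i^n-f_j^n)\,\xi\cdot\nu\,d\mathcal H^{d-1}$. Their sum vanishes. Finally, $|f^n|\lesssim M$. ∎

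*Proof of Lemma 2.2.* For a.e. $s>0$, compare $\chi^n$ with the partition that equals $\tilde\chi$ on $\{\zeta>s\}$ and $\chi^n$ elsewhere. The new interfaces on $\{\zeta=s\}$ cost at most $C\int_{\{\zeta=s\}}|\tilde\chi-\chi^n|\,d\mathcal H^{d-1}$. Integrating in $s$ and using the coarea formula gives (2.1).

At a point where $\chi^{n-1}=e_i$ and $\chi^n=e_j\neq e_i$, we have
$$f^n\cdot(\chi^{n-1}-\chi^n)\le-\lambda\sigma_{ij}+CM\,|G*\chi^{n-1}-\chi^{n-1}|,$$
which implies (2.2). Inequality (2.3) follows from (2.1) with $\tilde\chi=\chi^{n-1}$, (2.2) and (2.5). ∎

*Proof of Lemma 2.3.* Let $A$ be the union of the remaining phases and $v(\rho):=|A\cap B_\rho(x)|$. We first reassign $A\cap B_\rho$ to the phases in $I$ so that the energy in the open ball drops by at least $c\,\mathcal H^{d-1}(\partial^*A\cap B_\rho)$. If $I$ has one element, this is immediate.

If $I=\{1,2\}$, put $t_k:=\frac12(\sigma_{1k}-\sigma_{2k}+\sigma_{12})\in[0,\sigma_{12}]$. Then $t_1=0$ and $t_2=\sigma_{12}$. By the strict triangle inequality, $|t_k-t_l|\le\sigma_{kl}-c$ for every pair $k\ne l$ other than $\{1,2\}$. Choose $s$ uniformly at random in $(0,\sigma_{12})$, and give phase $k$ the label $1$ if $t_k<s$ and the label $2$ otherwise. The expected new surface tension of $\Sigma_{kl}$ is $|t_k-t_l|$, so some $s$ achieves the required drop.

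Minimality and the isoperimetric inequality now give $v^{(d-1)/d}\lesssim v'+Mv$ for a.e. $\rho<r$. The last term can be absorbed since $r\ll1/M$. If $v(r/2)>0$, integrating $(v^{1/d})'\gtrsim1$ yields $v(r)\gtrsim r^d$, contrary to the assumption.

If (2.4) fails with a small enough constant, the relative isoperimetric inequality shows that one phase fills almost all of $B_r(x)$. It then fills $B_{r/2}(x)$, so $x\notin K^n$. ∎

*Proof of Lemma 2.4.* The first claim follows from (2.1) with $\tilde\chi=\chi^*$ and from lower semi-continuity. At $x\in\Sigma_{ij}(\chi^*)$ the other phases of $\chi^*$ have density zero. Lemma 2.3 therefore removes them from $\chi^n$ in a fixed ball around $x$, for small $h$. In this ball $\Omega_i^n$ is a $\Lambda$-minimizer with $\Lambda\lesssim M$, and the regularity statement above applies. ∎

## 3 Dissipation and velocity

### 3.1 Idea of the proof

Suppose that a flat interface advances by the distance $hV$ in one step. On the new interface $G*\chi_i^{n-1}=\Phi(-V/M)$, so Lemma 2.1 gives $H^n=-\beta(V)$. This is the desired law up to the error
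$$|V-\beta(V)|\lesssim\frac1M\,V\beta(V),\tag{3.1}$$
which is small compared with the dissipation $V\beta(V)$. For $|V|\le M$, (3.1) follows from $|V-\beta(V)|\le|V|^3/6M^2$ and $|V|\leq2|\beta(V)|$. For $|V|\ge M$ it follows from $|\beta(V)|\ge M/2$.

As in [22], we cover most of the interface by balls in which it is nearly flat. There we compute with graphs. On the rest, the crude estimate (2.2) suffices.

### 3.2 Results

**Proposition 3.1 (Brakke's inequality for one step).** *For every $\delta\in(0,1)$ there is $M_\delta$ with the following property. For every $M\ge M_\delta$ there is $h_0(\delta,M,E_0)>0$ such that, for $h\le h_0$, $n\ge2$, and all smooth $\zeta\ge\delta$, $\psi\ge0$ with $\|\zeta\|_{C^2}+\|\psi\|_{C^1}\le1/\delta$,*
$$E(\chi^n,\zeta)-E(\chi^{n-1},\zeta)+\int\psi\,|\chi^n-\chi^{n-1}|\,dx\le h\int\mathcal B\,d\omega^n+\delta h,\tag{3.2}$$
*where*
$$\mathcal B:=-(1-\delta)\,\zeta\,|\mathbf H^n|^2+(\mathbf H^n\cdot\nu)\,D\varphi(\nu)\cdot\nabla\zeta+C\psi\,|\mathbf H^n|.$$

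### 3.3 Proofs

*Proof of Proposition 3.1.* Choose $M_\delta$ so large that $|\nabla\zeta|+\psi\ll\delta M\zeta$ for all test functions in the statement, and fix $M\ge M_\delta$. We write $C_*$ for constants that may also depend on $\delta,M,E_0$. Note that $|\mathcal B|\le C_*$.

*Step 1: Long steps.* The right-hand side of (3.2) is at least $-C_*h$. By (2.3), the left-hand side is at most $C_*h-c\delta M\|\chi^n-\chi^{n-1}\|_{L^1}$. Hence (3.2) holds unless
$$\|\chi^n-\chi^{n-1}\|_{L^1}\le C_*h.\tag{3.3}$$
Suppose that (3.2) fails along a sequence $h\to0$, with $n,\zeta,\psi$ and the iterates depending on $h$. By Lemma 2.1 and (3.3), we may assume that $\chi^{n-1}$ and $\chi^n$ converge in $L^1$ to the same partition $\chi^*$. Since $n\ge2$, Lemma 2.4 applies to both.

*Step 2: A competitor.* Fix $\gamma>0$. By the Vitali–Besicovitch theorem, finitely many disjoint closed balls, each inside a neighborhood provided by Lemma 2.4, cover the interfaces of $\chi^*$ up to $\omega_{\chi^*}$-measure $\gamma/2$.

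Consider one of these balls, with phases $i,j$ and coordinates $(x',x_d)$. In it, $\Omega_i^{n-1}$ and $\Omega_i^n$ are the subgraphs of functions $g_0$ and $g_1$, which converge in $C^1$ to the same $g^*$. Choose a smooth cut-off $\eta(x')\in[0,1]$ such that the graph of $g^*$ over $\operatorname{supp}\eta$ lies in the open ball. Put
$$w:=g_1-g_0,\qquad g_\eta:=g_0+\eta w.$$
By (3.3), $\int_{\operatorname{supp}\eta}|w|\,dx'\le C_*h$.

Let $\tilde\chi$ be obtained from $\chi^{n-1}$ by replacing $g_0$ with $g_\eta$ in each ball. Taking $\eta=1$ on a large enough set, we find an open set $U$, independent of $h$, on which $\eta=1$ and $\tilde\chi=\chi^n$, and such that $\omega_{\chi^*}(\mathbb T^d\setminus U)\le\gamma$.

*Step 3: The remainder.* The set $\{\chi^n\ne\chi^{n-1}\}$ is the disjoint union of $Y:=\{\tilde\chi\neq\chi^n\}$ and the layers between $g_0$ and $g_\eta$. On $Y$ we have $\tilde\chi=\chi^{n-1}$, and $Y\cap U=\emptyset$. Applying (2.1), and then (2.2) on $Y$, we bound the left-hand side of (3.2) by
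$$E(\tilde\chi,\zeta)-E(\chi^{n-1},\zeta)+\sqrt2\int_{\text{layers}}\psi\,dx+C_*\int_{\mathbb T^d\setminus U}|G*\chi^{n-1}-\chi^{n-1}|\,dx.\tag{3.4}$$
Choose a continuous $\kappa\ge\mathbf 1_{\mathbb T^d\setminus U}$ with $\int\kappa\,d\omega_{\chi^*}\le2\gamma$. By (2.5) and Lemma 2.4, the last term in (3.4) is at most $C_*\gamma h+o(h)$.

*Step 4: The energy of the graphs.* Let $F(p):=\varphi(-p,1)$. Since $\nabla g_\eta=(1-\eta)\nabla g_0+\eta\nabla g_1+w\nabla\eta$, convexity gives
$$F(\nabla g_\eta)-F(\nabla g_0)\le\eta\,DF(\nabla g_1)\cdot\nabla w+w\,DF(\nabla g_\eta)\cdot\nabla\eta=DF(\nabla g_1)\cdot\nabla(\eta w)+o(1)|w|.$$
Write $\zeta_1(x'):=\zeta(x',g_1(x'))$. Expanding $\zeta$ in $x_d$ around $g_1$, we obtain
$$\int\big(\zeta(x',g_\eta)F(\nabla g_\eta)-\zeta(x',g_0)F(\nabla g_0)\big)dx'\le\int\big(\zeta_1DF(\nabla g_1)\cdot\nabla(\eta w)+\eta w\,\partial_d\zeta\,F(\nabla g_1)\big)dx'+o(h).$$
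By Lemma 2.1, $-\nabla\cdot DF(\nabla g_1)=H^n$ weakly. We test this equation with $\zeta_1\eta w$ and use that $D\varphi(\nu)=(-DF,\;F-\nabla g_1\cdot DF)$. The right-hand side becomes
$$\int\eta w\,\big(\zeta H^n+D\varphi(\nu)\cdot\nabla\zeta\big)\,dx'+o(h).$$
Define $V$ on the graph of $g_1$ by $w=hV\sqrt{1+|\nabla g_1|^2}$, so that $\int\eta|V|\,d\omega^n\le C_*$. Summing over the balls, with $\eta:=0$ outside them, we find that (3.4) is at most
$$h\int\eta\,\big(\zeta VH^n+V\,D\varphi(\nu)\cdot\nabla\zeta+C\psi|V|\big)\,d\omega^n+C_*\gamma h+o(h).\tag{3.5}$$

*Step 5: Identification of the velocity.* Let $y=(x',g_1(x'))$ with $x'\in\operatorname{supp}\eta$, and let $Z$ be a standard Gaussian vector. Since $g_0,g_1\to g^*$ in $C^1$ and $\ell\to0$, we have uniformly in $x'$
$$G*\chi_i^{n-1}(y)=\mathbb P\big(g_1(x')+\ell Z_d<g_0(x'+\ell Z')\big)+o(1)=\Phi(-V/M)+o(1).$$
The phases other than $i$ and $j$ contribute $o(1)$ to $f^n(y)$. Therefore
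$$H^n=\lambda\big(2\,G*\chi_i^{n-1}-1\big)+o(1)=-\beta(V)+o(1).$$

*Step 6: Conclusion.* By (3.1) and the choice of $M_\delta$, the bracket in (3.5) is at most
$$-(1-\delta)\,\zeta\,V\beta(V)+\beta(V)\,D\varphi(\nu)\cdot\nabla\zeta+C\psi|\beta(V)|+o(1)|V|.$$
Since $V\beta(V)\ge\beta(V)^2$ and $\beta(V)=\mathbf H^n\cdot\nu+o(1)$, this is at most $\mathcal B+o(1)(1+|V|)$. By Lemma 2.4, replacing $\eta$ with $1$ costs another $C_*\gamma h+o(h)$. The constant $C_*$ does not depend on $\gamma$. Choosing $C_*\gamma<\delta$, we obtain (3.2) for small $h$, a contradiction. ∎

## 4 Distance function and clearing out

### 4.1 Results

For $x_0\in\mathbb T^d$ and $R\le\frac18$, let $\varrho=\varrho_{x_0,R}$ be the periodization of $\exp\big(-\sqrt{1+|x-x_0|^2/R^2}\big)$. Then $|\nabla\varrho|\le\varrho/R$, $\int\varrho\,dx\lesssim R^d$, and $\varrho\gtrsim1$ on $B_R(x_0)$.

**Proposition 4.1 (Clearing out).** *There are constants $p\ge4$ and $\theta>0$, depending only on $d,P,\sigma,\varphi$, with the following property. Let $h\to0$, $M\to\infty$ and $M^3h\to0$. If*
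$$\limsup_{h\to0}\int_t^{t+2R^2}E(\chi^h(s),\varrho_{x_0,R})\,ds\le\theta R^{d+1},$$
*then for small $h$ we have $K^n\cap B_{R/p}(x_0)=\emptyset$ whenever $t+\frac12R^2\le nh\le t+2R^2$.*

The proof is based on the function
$$u^n:=\min\{\operatorname{dist}(\cdot,K^n),\tfrac14\}.$$
For two-phase isotropic flows, it is classical that the distance to the front is a supersolution of the heat equation [17]. Lemma 4.3 below is a discrete, anisotropic and multi-phase version of this fact. We set
$$b_i:=\lambda\big(2\,G*\chi_i^{n-1}-1\big),\qquad r_1:=C_1/M,$$
where $C_1$ is a large constant fixed in the next lemma.

**Lemma 4.2 (Comparison from inside).** *Let $n\ge1$.*

*(i) If $r_1\le r\le\frac14$ and $B_r(x)\subset\Omega_i^{n-1}$, then $B_{r-\ell}(x)\subset\Omega_i^n$.*

*(ii) Let $y\in K^n$, and let $w$ be smooth near $y$ with $w(y)=0$, $\nabla w(y)\ne0$ and $\{w>0\}\subset\Omega_i^n$ near $y$. Then $b_i(y)\le-\nabla\cdot D\varphi(\nabla w)(y)$.*

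The function $u^n$ is locally semiconcave on $\{0<u^n<\frac14\}$, hence twice differentiable a.e. there. We write $Q:=-\operatorname{tr}\big(D^2\varphi(\nabla u^n)\nabla^2u^n\big)$, with the pointwise Hessian.

**Lemma 4.3 (Supersolution property).** *Let $n\geq1$ and $a:=\max\{(u^{n-1}-u^n)/h,\,-\lambda\}$. Almost everywhere on $\{2r_1\le u^n<\frac14\}$,*
$$|a|\le\lambda\qquad\text{and}\qquad a\le Q+\frac{C}{M^2(u^n)^3}+1.\tag{4.1}$$
*Moreover, for every Lipschitz function $\psi\ge0$ with compact support in $\{0<u^n<\frac14\}$,*
$$\int\psi\,Q\,dx\le\int D\varphi(\nabla u^n)\cdot\nabla\psi\,dx.\tag{4.2}$$

### 4.2 Proofs

*Proof of Proposition 4.1.*

*Step 1: A profile.* Let $p,A\geq4$ be constants to be fixed, and let $h$ be so small that $M\gg p/R$. Let $q\in C^2([0,\infty))$ vanish on $[R,\infty)$ and satisfy
$$q'(s)=-\kappa(s)\,\frac pR\Big(1-\frac sR\Big)_+^{p-1}\exp\Big(\frac A{M^2s^2}\Big).$$
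Here $\kappa$ is a smooth cut-off with $\kappa=0$ on $[0,3r_1]$, $\kappa=1$ on $[4r_1,\infty)$, $0\le\kappa\le1$ and $|\kappa'|\lesssim M$. Once $A$ is fixed,
$$q\lesssim1,\qquad|q'|\lesssim p/R,\qquad|q''|\lesssim pM/R.$$
For $4r_1\le s<R$ we have
$$q''=|q'|\Big(\frac{p-1}{R-s}+\frac{2A}{M^2s^3}\Big),\qquad\Big(1-\frac sR\Big)^p\le q\le\frac{R-s}p\,|q'|.\tag{4.3}$$

*Step 2: One step.* Write $u=u^n$. Where $u<2r_1$, Lemma 4.2(i) gives $u^{n-1}<3r_1$, so $q(u)=q(u^{n-1})$. Where $u\ge R$, we have $q(u)=0\le q(u^{n-1})$. Elsewhere we use that $q$ is non-increasing and $u^{n-1}\le u+ha$. By Taylor's formula and (4.1),
$$q(u)-q(u^{n-1})\le q(u)-q(u+ha)\le h\,|q'(u)|\Big(Q+\frac C{M^2u^3}+1\Big)+Ch^2M^3\frac pR.$$
Set $y_n:=\int\varrho\,q(u^n)\,dx$. We multiply by $\varrho$, integrate, and apply (4.2) with $\psi=-\varrho\,q'(u)$. Since $D\varphi(\nabla u)\cdot\nabla u=\varphi(\nabla u)$, this gives
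$$\frac{y_n-y_{n-1}}h\le\int\varrho\,\Big[-q''(u)\,\varphi(\nabla u)+C|q'(u)|\Big(\frac1R+\frac1{M^2u^3}\Big)\Big]dx+o(1).$$

On $\{0<u<\frac14\}$ we have $|\nabla u|=1$, hence $\varphi(\nabla u)\gtrsim1$. We fix $A$ so that the second term of $q''$ in (4.3) absorbs the term $1/M^2u^3$. For $p\gg1$, (4.3) then bounds the bracket by $-cp^2R^{-2}q(u)$ on $\{u\ge4r_1\}$. On $\{u<4r_1\}$, the bracket is at most $-cp^2R^{-2}q(u)+CpM/R$.

By (2.4), every $x$ with $u(x)<4r_1$ satisfies $\omega^n(B_{5r_1}(x))\gtrsim M^{1-d}$. Fubini's theorem therefore gives
$$\int_{\{u<4r_1\}}\varrho\,dx\lesssim\frac1M\,E(\chi^n,\varrho).$$
The factors of $M$ cancel, and we arrive at the tube estimate
$$\frac{y_n-y_{n-1}}h\le-\frac{cp^2}{R^2}\,y_n+\frac{Cp}R\,E(\chi^n,\varrho)+o(1).\tag{4.4}$$

*Step 3: Iteration.* We always have $y_n\lesssim R^d$. Iterating (4.4) from time $t$, we obtain for $t+\frac12R^2\le nh\le t+2R^2$
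$$y_n\le C\big(e^{-cp^2}+p\,\theta\big)R^d+o(1).$$
If $K^n$ meets $B_{R/p}(x_0)$, then $u^n\le2R/p$ on this ball. By (4.3), $q(u^n)\geq(1-2/p)^p\gtrsim1$ there, so $y_n\gtrsim p^{-d}R^d$. The two bounds are incompatible if we choose first $p$ large and then $\theta$ small. ∎

*Proof of Lemma 4.2.*

*Step 1: Filling a set with phase $i$.* Let $\vartheta:=\sum_k\sigma_{ik}\chi_k^n\geq0$. Let $U$ be a Lipschitz domain with $\omega^n(\partial U)=0$. Let $X$ be a Lipschitz vector field with $X\cdot z\le\varphi(z)$ for all $z$, and with $X\cdot\nu_U=\varphi(\nu_U)$ on the part of $\partial U$ where $\vartheta\ne0$. We claim that
$$0\le\int_U\vartheta\,(\nabla\cdot X-b_i)\,dx.\tag{4.5}$$
Replace $\chi^n$ by $e_i$ in $U$. Since $|\sigma_{ik}-\sigma_{il}|\le\sigma_{kl}$, the energy $E$ changes by at most
$$\int_{\partial U}\vartheta\,\varphi(\nu_U)\,d\mathcal H^{d-1}-\int_U\varphi(\nabla\vartheta)\le\int_U\vartheta\,\nabla\cdot X\,dx.$$
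The triangle inequality also gives
$$f_k^n-f_i^n=\lambda\sum_l(\sigma_{kl}-\sigma_{il})\,G*\chi_l^{n-1}\ge\sigma_{ik}\,b_i.$$
So the linear term changes by at most $-\int_U\vartheta\,b_i\,dx$, and (4.5) follows from minimality.

*Step 2: Argument for (i).* We first note that if $B_r(x)\subset\Omega_i^{n-1}$, then for all $y$
$$b_i(y)\ge\beta\Big(\frac{r-|y-x|}h\Big)-\frac{CM^2h}r.\tag{4.6}$$
To see this, split a standard Gaussian vector as $Z=(Z_1,Z')$ with $Z_1$ in the direction of $y-x$. Then $y+\ell Z\in B_r(x)$ whenever $\big||y-x|+\ell Z_1\big|<r-\ell^2|Z'|^2/r$. This event has probability at least $\Phi\big((r-|y-x|)/\ell\big)-C\ell/r$.

By (4.6), $b_i\ge\beta(M)-CM^3h\ge M/2$ on $B_{r-\ell}(x)$. For a.e. $\rho\in(r/2,r-\ell)$, apply (4.5) with $U=B_\rho(x)$ and $X(z)=|z-x|\,D\varphi(z-x)/\rho$. Here $\nabla\cdot X\lesssim1/r\le M/C_1$. For $C_1$ large, the bracket in (4.5) is negative, so $\vartheta=0$ on $U$.

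*Step 3: Argument for (ii).* Suppose that the inequality fails. Replace $w$ by $w-|\cdot-y|^4$ and put $X:=-D\varphi(\nabla w)$. Then $\nabla\cdot X<b_i$ on a small ball $B$ around $y$. For a.e. small $s>0$, the set $U:=\{w>-s\}\cap B$ is admissible in Step 1, because near $\partial B$ it is contained in $\Omega_i^n$. By (4.5), $\vartheta=0$ on $U$. Since $U$ is a neighborhood of $y$, this contradicts $y\in K^n$. ∎

*Proof of Lemma 4.3.*

*Argument for (4.1).* Let $x$ be a point of twice differentiability, and put $r:=u^n(x)$ and $r':=u^{n-1}(x)$. Lemma 4.2(i) gives $a\le M\le\lambda$. Let $y\in K^n$ be a nearest point to $x$, and let $i$ be the phase of $\chi^n$ that contains $B_r(x)$.

If $z$ is close to $y$ and $u^n(z+x-y)>r$, then the largest ball around $z+x-y$ that avoids $K^n$ contains both $z$ and $x$. Hence $z\in\Omega_i^n$. We may therefore apply Lemma 4.2(ii) to the second-order Taylor polynomial of $u^n(\cdot+x-y)-r$ at $y$, lowered by $\varepsilon|\cdot-y|^2$, and let $\varepsilon\to0$. We may also apply it to $r-|\cdot-x|$. This yields
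$$b_i(y)\le\min\{Q(x),\,C/r\}.$$

If $a=-\lambda$, then $a\le b_i(y)\le Q(x)$ and we are done. Otherwise $r'\ge r-\lambda h\ge r_1$. By Lemma 4.2(i), the phase of $\chi^{n-1}$ that contains $B_{r'}(x)$ is again $i$. Then (4.6) gives
$$\beta(a)\le b_i(y)+1\le\min\{Q(x),\,C/r\}+1.$$
If $a\le0$, then $a\le\beta(a)$. If $0<a\le M$, then $a\le2\beta(a)\lesssim1/r$, and so
$$a\le\beta(a)+\frac{a^3}{6M^2}\le\beta(a)+\frac C{M^2r^3}.$$
In both cases (4.1) follows.

*Argument for (4.2).* Let $\tilde\varphi$ be smooth and convex, with $\tilde\varphi=\varphi$ outside $B_{1/2}$. Let $u_\varepsilon$ be mollifications of $u^n$. On $\operatorname{supp}\psi$, semiconcavity bounds the functions $-\nabla\cdot D\tilde\varphi(\nabla u_\varepsilon)$ from below, uniformly in $\varepsilon$. They converge a.e. to $Q$, since $|\nabla u^n|=1$ a.e. there. Multiply by $\psi$, integrate by parts, and apply Fatou's lemma. ∎

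## 5 Convergence

We need two facts from geometric measure theory. The first is used in the same way in [28, 29].

**Lemma 5.1 (Tangential fluxes).** *Let $X$ be an $\mathbb R^m$-valued Radon measure on an open subset of $\mathbb R^m$ whose divergence is a Radon measure. Let $S$ be $(m-1)$-rectifiable with locally finite measure. Then the density of $X$ with respect to $\mathcal H^{m-1}\llcorner S$ is tangent to $S$ almost everywhere.*

A *varifold* $\mathcal V$ is a finite measure on pairs $(x,\pm\nu)$, and its *weight* is its marginal in $x$. We say that $\mathcal V$ has *bounded first variation* if the left-hand side of (1.3), integrated against $\mathcal V$, is bounded by a multiple of $\|\xi\|_\infty$.

**Lemma 5.2 (Rectifiability).** *Let $\mathcal V$ have bounded first variation, and let its weight $\omega$ have positive upper $(d-1)$-density $\omega$-a.e. Then $\omega$ is rectifiable and $\mathcal V$ is concentrated on its normals. In particular, $\mathcal V$ is determined by the measure $\zeta\mapsto\int\zeta\,\varphi(\nu)\,d\mathcal V$.*

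For integrality we use Allard's theorem [2] in the form given by De Rosa [14, Theorem 4.1]. It states that if integral varifolds with uniformly bounded $\varphi$-first variations converge to a varifold with positive lower density a.e., then the limit is integral. Its hypothesis on the integrand, the atomic condition, amounts to strict convexity in codimension one [12].

### 5.1 Proof of Theorem 1.2

*Step 1: Choice of $M(h)$.* For $k\geq2$ take $M_k\ge\max\{k,M_{1/k}\}$, with $M_{1/k}$ from Proposition 3.1. Take $h_k\downarrow0$ with $h_k\le h_0(1/k,M_k,E_0)$ and $M_k^3h_k\le1/k$. For $h\in(h_{k+1},h_k]$ put $M:=M_k$ and $\delta:=1/k$.

Write $\mu_t^h:=E(\chi^h(t),\cdot)$. Let $\omega_t^h$ and $\mathbf H^h$ be the piecewise constant interpolations in time, with $\mathbf H^0:=0$. Fix smooth functions $\zeta>0$ and $\psi\ge0$ of $(t,x)$. On bounded time intervals, they are admissible in Proposition 3.1 for small $h$. We sum (3.2) over the steps, using (2.3) for $n=1$. Since $|\mathbf H^h|\lesssim M$ and $M^2h\to0$, we obtain
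$$\begin{aligned}&\mu_t^h(\zeta(t))\Big|_{t_1}^{t_2}+\sum_{t_1<nh\le t_2}\int\psi(nh)\,|\chi^n-\chi^{n-1}|\,dx\\&\le\int_{t_1}^{t_2}\!\!\int\Big(-(1-\delta)\zeta|\mathbf H^h|^2+(\mathbf H^h\cdot\nu)\,D\varphi(\nu)\cdot\nabla\zeta+\varphi(\nu)\,\partial_t\zeta+C\psi|\mathbf H^h|\Big)d\omega_t^h\,dt+o(1),\end{aligned}\tag{5.1}$$
uniformly for $t_1<t_2$ in bounded sets.

*Step 2: Compactness.* Taking $\zeta=1$ and $\psi=0$ gives, for every $T$,
$$\limsup_{h\to0}\int_0^T\!\!\int|\mathbf H^h|^2\,d\omega_t^h\,dt\le E_0.\tag{5.2}$$
For time-independent $\zeta>0$ and $\psi=0$, Young's inequality gives
$$\mu_{t_2}^h(\zeta)\le\mu_{t_1}^h(\zeta)+C\int_{t_1}^{t_2}\mu_t^h\big(|\nabla\zeta|^2/\zeta\big)\,dt+o(1).\tag{5.3}$$
We apply Helly's theorem to a countable dense family of such $\zeta$. This yields a subsequence with $\mu_t^h\rightharpoonup\mu_t$ for all $t\ge0$, and the limit satisfies (5.3) without the error term.

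Next we use (5.1) with $\zeta=1$ and with $A\psi$ in place of $\psi$. We divide by $A$, let $h\to0$, and then let $A\to\infty$. By (5.2),
$$\limsup_{h\to0}\sum_{t_1<nh\le t_2}\int\psi(nh)\,|\chi^n-\chi^{n-1}|\,dx\lesssim E_0^{1/2}\Big(\int_{t_1}^{t_2}\mu_t(\psi^2)\,dt\Big)^{1/2}.\tag{5.4}$$
With $\psi=1$, the bound of Lemma 2.1 and the Arzelà–Ascoli theorem give a further subsequence with $\chi^h(t)\to\chi(t)$ in $L^1$ for all $t$. The limit is $\frac12$-Hölder continuous and $\chi(0)=\chi^0$. For general $\psi$, (5.4) shows that $\partial_t\chi$ is a Radon measure with $|\partial_t\chi|\ll\mu_t\,dt$, in the sense of absolute continuity.

Lower semi-continuity gives $\mu_t\ge E(\chi(t),\cdot)$, and hence $\liminf_{t\downarrow0}\mu_t(\zeta)\ge\mu_0(\zeta)$. The reverse inequality follows from (5.3). This proves (c).

*Step 3: Positive upper density.* We follow Ilmanen [19]. By (5.3) and Gronwall's inequality, $\mu_s(\varrho_{x,R})\lesssim\mu_t(\varrho_{x,R})$ for $t\le s\le t+2R^2$. Proposition 4.1 therefore provides $\theta'>0$ such that
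$$\mu_t(\varrho_{x,R})\le\theta'R^{d-1}\quad\Longrightarrow\quad\mu_s(B_{R/p}(x))=0\ \text{ for all } s\in[t+\tfrac12R^2,\,t+2R^2].\tag{5.5}$$
For $k\geq8$, let $Z_k$ be the set of $(t,x)\in\operatorname{spt}(\mu_t\,dt)$ for which the left-hand condition holds for all $R<1/k$. Let $(t,x),(t',x')\in Z_k$ with $0<t'-t<k^{-2}$. Then (5.5) with $R^2=t'-t$ gives $t'-t\le p^2|x-x'|^2$.

Fix a time interval $J$ of length less than $k^{-2}$ and a ball $B$ of small radius $\rho$. The times occurring in $Z_k\cap(J\times B)$ lie in an interval of length $4p^2\rho^2$. At each of these times $\mu_t(B)\lesssim\rho^{d-1}$, by the definition of $Z_k$. Covering the torus by $C\rho^{-d}$ such balls, we see that the $\mu_t\,dt$-measure of $Z_k\cap(J\times\mathbb T^d)$ is at most $C\rho^{-d}\rho^2\rho^{d-1}=C\rho$. Hence every $Z_k$ is a null set.

If $\mu_t(B_r(x))=o(r^{d-1})$, then $\mu_t(\varrho_{x,R})=o(R^{d-1})$. So for a.e. $t$, the measure $\mu_t$ has positive upper $(d-1)$-density $\mu_t$-a.e.

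*Step 4: Rectifiability and integrality.* Let $\mathcal V_t^h$ be the varifold associated with $\omega_t^h$. After passing to a subsequence, $\mathcal V_t^h\,dt\rightharpoonup\mathcal V_t\,dt$. Denote the weight of $\mathcal V_t$ by $\omega_t$. For a.e. $t$ and all $\zeta$ we have $\int\zeta\varphi(\nu)\,d\mathcal V_t=\mu_t(\zeta)$.

By (5.2) we may also assume that $\mathbf H^h\omega_t^h\,dt\rightharpoonup\mathbf H\,\omega_t\,dt$ with $\mathbf H\in L^2(\omega_t\,dt)$. The weighted $L^2$-norms are lower semi-continuous under this convergence. The Euler–Lagrange equation of Lemma 2.1 passes to the limit, so $\mathcal V_t$ has bounded first variation for a.e. $t$. By Step 3 and Lemma 5.2, $\omega_t$ is rectifiable, $\mu_t=\varphi(\nu)\omega_t$, and (1.3) holds.

By Fatou's lemma, for a.e. $t$ there is a subsequence along which $\int|\mathbf H^h|^2\,d\omega_t^h$ is bounded and $\mathcal V_t^h$ converges. By Lemma 5.2 the limit is determined by $\mu_t$, so it equals $\mathcal V_t$. Being rectifiable, it has positive lower density a.e. If the $\sigma_{ij}$ are integers, the $\mathcal V_t^h$ are integral, and Allard's theorem shows that $\mathcal V_t$ is integral.

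*Step 5: Brakke's inequality.* Let $b(t,x,\nu)$ be a continuous vector field, even in $\nu$. We claim that
$$\int_{t_1}^{t_2}\!\!\int\mathbf H^h\cdot b(t,x,\nu)\,d\omega_t^h\,dt\to\int_{t_1}^{t_2}\!\!\int\mathbf H\cdot b(t,x,\nu)\,d\omega_t\,dt.\tag{5.6}$$
We freeze the normal. Choose a continuous $\xi(t,x)$ that is $\varepsilon$-close to $b(t,x,\nu(t,x))$ in $L^2(\omega_t\,dt)$. Since $\mathcal V_t$ is concentrated on the normals of $\omega_t$,
$$\lim_{h\to0}\iint|b-\xi|^2\,d\mathcal V_t^h\,dt=\iint|b-\xi|^2\,d\omega_t\,dt\le\varepsilon^2.$$
By (5.2), replacing $b$ with $\xi$ changes either side of (5.6) by $O(\varepsilon)+o(1)$. For $\xi$ the convergence is known, which proves the claim.

The choice $b=(\mathrm{Id}-\nu\otimes\nu)\,\xi$, with arbitrary continuous $\xi$, shows that $\mathbf H$ is parallel to $\nu$. This completes (a). The choice $b=(D\varphi(\nu)\cdot\nabla\zeta)\,\nu$ lets us pass to the limit in (5.1) with $\psi=0$. This gives (1.4) for smooth positive $\zeta$, and (b) follows by approximation.

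*Step 6: The motion of the phases.* Consider the space-time vector measure
$$X:=\big(\varphi(\nu),\;(\mathbf H\cdot\nu)\,D\varphi(\nu)\big)\,\omega_t\,dt.$$
By (1.4), its divergence is a non-positive distribution, hence a Radon measure.

Let $S$ be the reduced boundary of $\{\chi_i=1\}$ in space-time, with outer normal $(n_t,n_x)$. By Step 2, both $|\nabla\chi_i|\,dt$ and $|\partial_t\chi_i|$ are absolutely continuous with respect to $\omega_t\,dt$. Hence $\omega_t\,dt$ has positive density with respect to $\mathcal H^d\llcorner S$ almost everywhere on $S$. Lemma 5.1 yields
$$\varphi(\nu)\,n_t+(\mathbf H\cdot\nu)\,D\varphi(\nu)\cdot n_x=0\quad\mathcal H^d\text{-a.e. on } S.$$
In particular $n_x\ne0$.

By slicing, $|n_x|\,\mathcal H^d\llcorner S=|\nabla\chi_i|\,dt$ and $n_x=|n_x|\,\nu_i$. Since $\omega_t$ is rectifiable and $|\nabla\chi_i|\lesssim\omega_t$, we have $\nu_i=\pm\nu$ almost everywhere. Therefore $-n_t=(\mathbf H\cdot\nu_i)\,|n_x|$, and
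$$\partial_t\chi_i=-n_t\,\mathcal H^d\llcorner S=(\mathbf H\cdot\nu_i)\,|\nabla\chi_i|\,dt.$$
This is (d), and the proof is complete. ∎

### 5.2 Proofs of the lemmas

*Proof of Lemma 5.1.* Let $X_0$ denote the density. By the differentiation theorem for measures, at a.e. $x\in S$ the blow-ups $r^{1-m}X(x+r\,\cdot)$ converge to $X_0(x)\,\mathcal H^{m-1}\llcorner T_xS$, and $|\nabla\cdot X|(B_r(x))=O(r^{m-1})$. The divergences of the blow-ups then have mass $O(r)$ on bounded sets. So the limit is divergence-free, which forces $X_0(x)\in T_xS$. ∎

*Proof of Lemma 5.2.* Disintegrate $\mathcal V=\omega\otimes\pi_x$ and set
$$T(x):=\int\big(\varphi(\nu)\,\mathrm{Id}-\nu\otimes D\varphi(\nu)\big)\,d\pi_x(\nu).$$
By assumption, the row-wise divergence of $T\omega$ is a measure. Since $\operatorname{tr}T\gtrsim1$, the measures $|T|\omega$ and $\omega$ are comparable.

If $T(x)e=0$ for a unit vector $e$, then
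$$0=D\varphi(e)\cdot T(x)e=\int\Big(\varphi(\nu)\varphi(e)-\big(D\varphi(e)\cdot\nu\big)\big(D\varphi(\nu)\cdot e\big)\Big)\,d\pi_x(\nu).$$
By (1.1) this forces $\pi_x=\delta_{\pm e}$, an argument taken from [12]. In particular, $T$ has rank at least $d-1$.

We now use [6, Proposition 3.1]. It states that if the divergence of a matrix-valued measure is a measure and its polar has rank at least $k$ a.e., then its restriction to the set of positive upper $k$-density is $k$-rectifiable. Hence $\omega$ is $(d-1)$-rectifiable. Applied to the rows of $T\omega$, Lemma 5.1 shows that $T(x)$ annihilates the normal of $\omega$ for $\omega$-a.e. $x$. So $\pi_x$ is the Dirac mass at this normal. ∎
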